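# A short proof of unobstructedness and smoothing for Calabi–Yau varieties with isolated complete intersection singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman and Laza proved a first order smoothing theorem and an unobstructedness theorem for Calabi–Yau varieties with an isolated strictly log canonical singularity. We deduce both from one patching lemma for closed forms on the smooth locus. The proof uses neither higher Du Bois singularities nor $T^1$-lifting. It works for isolated complete intersection singularities in every dimension at least 3, with no log canonical hypothesis: deformations are unobstructed, and the variety is smoothable if none of its singular points is terminal.

## 1. Introduction

Throughout, $Y$ is a compact connected complex space of dimension $n\ge 3$ satisfying the following conditions.

- **(H1)** $Y$ is a local complete intersection with finite singular set $\Sigma$. Put $V=Y\setminus\Sigma$.
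- **(H2)** The dualizing sheaf $\omega_Y$ is generated by a global section $\varphi$.
- **(H3)** There is a resolution $\pi\colon\widehat Y\to Y$, an isomorphism over $V$, such that $E=\pi^{-1}(\Sigma)_{\rm red}$ is a simple normal crossing divisor and $\widehat Y$ satisfies the $\partial\bar\partial$-lemma.

Let $\mathbb T^1_Y$ and $T^1_x$ be the spaces of first order deformations of $Y$ and of the germ $(Y,x)$. If the singularities are hypersurface singularities, a *first order smoothing* is an element of $\mathbb T^1_Y$ whose image lies outside $\mathfrak m_xT^1_x$ for every $x\in\Sigma$.

A point $x\in\Sigma$ is *terminal* if $\pi^*\varphi$ is holomorphic near $\pi^{-1}(x)$ and vanishes on $\pi^{-1}(x)$. Terminal points are canonical, and hence rational.

### The theorems of Friedman and Laza

Friedman and Laza call $Y$ a *strict 0-liminal Calabi–Yau variety* if, in addition, $\Sigma$ is a single point which is Du Bois but not rational, $H^i(Y,\mathcal O)=0$ for $0<i<n$, and $H^i(\widehat Y,\mathcal O)=0$ for $i>0$. Their main results for such $Y$ are the following [FL, Theorems 0.1 and 0.2, Corollary 0.3].

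1. Suppose the singularity is a hypersurface singularity. If it is weighted homogeneous, or if $n=3$ and $H^2(E_i,\mathcal O)=0$ for every component $E_i$ of $E$, then $Y$ has a first order smoothing.
2. If $n=3$ and $\operatorname{Aut}Y$ is discrete, then the deformations of $Y$ are unobstructed.
3. Under both sets of hypotheses, $Y$ is smoothable.

These extend work on rational singularities by Namikawa [Na], Namikawa–Steenbrink [NS], Gross [Gro] and Friedman–Laza [FL1].

### The best previous results

Assume that the singularities are Du Bois and $H^1(Y,\mathcal O)=0$. Building on work of Imagi [Im1], Friedman [Fr, Theorem 1.6] proved unobstructedness for all $n\ge3$. Tenie [Te] proved smoothability when all singular points are hypersurface singularities that are not 1-Du Bois. This includes 0-liminal hypersurface points. She also treats complete intersections under a further local condition. Imagi [Im2] has related results for log canonical singularities that need not be complete intersections.

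### What is new

**Theorem.** *Let $Y$ satisfy (H1)–(H3).*

**(A)** *The map*
$$\mathbb T^1_Y\longrightarrow\bigoplus_{x\in\Sigma\ \text{not terminal}}T^1_x/\mathfrak m_xT^1_x$$
*is surjective.*

**(B)** *The deformations of $Y$ are unobstructed: the base of its Kuranishi family is smooth.*

**(C)** *If no point of $\Sigma$ is terminal, then $Y$ is smoothable.*

A non-rational point is not terminal, so (A), (B) and (C) contain statements 1, 2 and 3 respectively. To my knowledge, (B) is new without the Du Bois and $H^1$ hypotheses, and (A) and (C) are new for general non-terminal complete intersections.

The main contribution is the proof. The simplest earlier route I know to statements 1–3 goes through [Fr] and [Te]. Like ours, it uses depth and the degeneration of a logarithmic Hodge spectral sequence. The remaining ingredients compare as follows.

| | Earlier route | This paper |
|---|---|---|
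| First order smoothing | The Du Bois complex; duality; Steenbrink's vanishing theorems [St]; the theorem that isolated 1-Du Bois complete intersections are rational [FL2] | Lemmas 1 and 2, and one use of Grauert–Riemenschneider vanishing |
| Unobstructedness | $T^1$-lifting; duality and base change over Artin rings; reflexivity of $\Omega^1_Y$; [St] when $n\ge4$ | Lemmas 1 and 2, and two elementary local lemmas |

The original proof in [FL] rests on a seven-part local structure theorem, [FL, Theorem 2.1], which we bypass. We use no result proved in [FL], [Fr] or [Te].

Several ideas come from earlier work. Deforming the volume form as a closed decomposable form is Goto's approach [Go] to the Bogomolov–Tian–Todorov theorem. The use of compact supports in the smooth locus appears in [Im1] and [Fr]. Measuring local deformations by logarithmic forms on a resolution goes back to [NS], and lifting statements like Proposition 3(a) underlie [FL1], [FL] and [Te].

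## 2. Classical facts

Forms are $C^\infty$ and complex valued unless called holomorphic. We write $F^p$ for the forms all of whose components have type $(r,s)$ with $r\ge p$. Contraction with $\varphi$ identifies $T_V$ with $\Omega_V^{n-1}$. We ignore the signs in standard cohomological identifications, since they affect no statement.

Choose pairwise disjoint neighbourhoods $X_x$ of the points $x\in\Sigma$, of the form
$$X_x=\{f_1=\dots=f_c=0\}\subset B\subset\mathbb C^N .$$
Here $B$ is a small ball centred at $x=0$, with coordinates $z_1,\dots,z_N$, and $N=n+c$ is the embedding dimension. The Jacobian matrix $J=(\partial f_a/\partial z_j)$ then vanishes at $x$ and has rank $c$ on $U_x=X_x\setminus\{x\}$. Put $\widehat X_x=\pi^{-1}(X_x)$. We drop the subscript when $x$ is fixed.

**Depth** ([BS, Chapter II], [Sch]). Since $X$ is Stein and has depth $n\ge3$ at $x$,
$$\mathcal O(B)\to\mathcal O(X)=\mathcal O(U)\ \text{ is onto},\qquad H^1(U,\mathcal O)=0. \tag{1}$$
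The depth condition also gives $\operatorname{Ext}^i_\Sigma(\Omega^1_Y,\mathcal O_Y)=0$ for $i\le2$, and likewise on $X$. So restriction gives Schlessinger's isomorphisms
$$\mathbb T^1_Y\cong H^1(V,\Omega^{n-1}),\qquad T^1_x=\mathcal O(X)^c/J\mathcal O(X)^N\cong H^1(U,\Omega^{n-1}). \tag{2}$$
The second is the connecting map of the normal bundle sequence, which reads
$$0\to\Omega^{n-1}_U\xrightarrow{\ \xi\mapsto(dz_j\wedge\xi/\varphi)_j\ }\mathcal O_U^N\xrightarrow{\ J\ }\mathcal O_U^c\to0. \tag{3}$$

**Grauert–Riemenschneider vanishing** ([GR], [Ta]). We have $H^1(\widehat X,\Omega^n_{\widehat X})=0$.

**Deligne's theorem.** A *logarithmic form* on an open subset of $\widehat Y$ is a form which is locally a sum of wedge products of smooth forms with holomorphic sections of $\Omega^\bullet_{\widehat Y}(\log E)$.

> **(D)** If a logarithmic form $\gamma\in F^p$ on $\widehat Y$ is exact on $V$, then $\gamma=d\beta$ for a logarithmic form $\beta\in F^p$ on $\widehat Y$.

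Indeed, logarithmic forms compute $H^*(V,\mathbb C)$, and the $E_1$-degeneration of the logarithmic Hodge spectral sequence says that $d$ is strict for $F$ [De1, 1.3.2, 3.1.8, 3.2.13].

Deligne's proof needs only the Hodge decomposition on $\widehat Y$ and on the intersections of components of $E$ [De2, 8.1.9]. On $\widehat Y$ this follows from (H3). The intersections lie in fibres of a modification, so they are Moishezon and also satisfy the $\partial\bar\partial$-lemma [DGMS, §5].

## 3. The patching lemma

**Lemma 1.** *Let $\{Y_i\}$ be an open cover of $Y$ in which each singular point lies in only one member. Let $\sigma_i$ be closed $n$-forms on $Y_i\cap V$, with $\sigma_i-\sigma_j\in F^p$ on overlaps. Then there is a closed $n$-form $\sigma$ on $V$ such that each $\sigma-\sigma_i$ lies in $F^p$ and is logarithmic on $\pi^{-1}(Y_i)$.*

No growth condition is imposed on the $\sigma_i$ near $\Sigma$.

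*Proof.* Take a finite smooth partition of unity $\{\rho_j\}$ subordinate to the cover, and put $\tau=\sum\rho_j\sigma_j$. On $Y_i\cap V$, the form
$$\tau-\sigma_i=\sum_j\rho_j(\sigma_j-\sigma_i)$$
lies in $F^p$ and vanishes near $\Sigma\cap Y_i$. Since the $\sigma_i$ are closed, $d\tau$ lies in $F^p$ and vanishes near $\Sigma$. It therefore extends by zero to a smooth form on $\widehat Y$, which is exact on $V$. By (D), $d\tau=d\beta$ with $\beta\in F^p$ logarithmic. Take $\sigma=\tau-\beta$. ∎

If $\sigma\in F^{n-1}$ is a closed $n$-form, its component $\sigma^{n-1,1}$ is $\bar\partial$-closed. We write $[\sigma]$ for the class of this component in $H^1(\Omega^{n-1})$.

**Lemma 2.** *Every class in $H^1(U_x,\Omega^{n-1})$ or in $H^1(V,\Omega^{n-1})$ equals $[\sigma]$ for a closed $n$-form $\sigma\in F^{n-1}$.*

*Proof.* Let $\theta$ be a $\bar\partial$-closed $(n-1,1)$-form on an open set $W\subset V$ with $H^1(W,\mathcal O)=0$. Then $d\theta$ is a $\bar\partial$-closed $(n,1)$-form. As $\Omega^n_W\cong\mathcal O_W$, we have $d\theta=\bar\partial\alpha=d\alpha$ for an $(n,0)$-form $\alpha$. So $\theta-\alpha$ is closed. By (1), this settles the case of $U_x$.

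For $\theta$ on $V$, do this on each $U_x$ and on coordinate balls covering $V$. Then apply Lemma 1 with $p=n$ to the resulting forms $\theta-\alpha_i$. ∎

## 4. First order smoothings

Let $L_x\subset T^1_x$ be the image of the restriction map
$$H^1(\widehat X_x,\Omega^{n-1}(\log E))\to H^1(U_x,\Omega^{n-1}).$$
Part (A) of the Theorem is immediate from the next proposition.

**Proposition 3.**

*(a) The map $\mathbb T^1_Y\to\bigoplus_{x\in\Sigma}T^1_x/L_x$ is surjective.*

*(b) If $x$ is not terminal, then $L_x\subset\mathfrak m_xT^1_x$.*

*Proof.* (a) By Lemma 2, represent given classes in the $T^1_x$ by closed forms $\sigma_x\in F^{n-1}$ on $U_x$. Apply Lemma 1 with $p=n-1$ to the cover consisting of the $X_x$ and $V$, taking the zero form on $V$. We obtain a closed form $\sigma\in F^{n-1}$ on $V$ such that each $\sigma-\sigma_x$ is logarithmic on $\widehat X_x$. So $[\sigma]\in\mathbb T^1_Y$ restricts to $[\sigma_x]$ modulo $L_x$.

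(b) Represent a class in $L_x$ by a $\bar\partial$-closed logarithmic $(n-1,1)$-form $\theta$ on $\widehat X$. Let $y$ be a local reduced equation of $E$. The function $z_j$ vanishes on $E$, so locally $z_j=yh$ and
$$dz_j=y\,(dh+h\,dy/y).$$
A logarithmic $(n,1)$-form becomes smooth when multiplied by $y$. Hence $dz_j\wedge\theta$ is a smooth $\bar\partial$-closed $(n,1)$-form on all of $\widehat X$. By Grauert–Riemenschneider vanishing,
$$dz_j\wedge\theta=\bar\partial\alpha_j$$
for smooth $(n,0)$-forms $\alpha_j$ on $\widehat X$. Define functions $g_1,\dots,g_c$ on $U$ by
$$g_a\,\varphi=\sum_j\frac{\partial f_a}{\partial z_j}\,\alpha_j. \tag{4}$$
Then $\bar\partial(g_a\varphi)=df_a\wedge\theta=0$ on $U$, so $g_a\in\mathcal O(X)$ by (1). By the definition of the connecting map of (3), the vector $g=(g_a)$ represents the class of $\theta$ in $T^1_x$.

The right side of (4) is smooth on $\widehat X$, and it vanishes on $\pi^{-1}(x)$ because $J(x)=0$. If some $g_a(x)$ were nonzero, then $\pi^*\varphi$ would be holomorphic near $\pi^{-1}(x)$ and vanish on it. Then $x$ would be terminal. Hence $g(x)=0$, and the class lies in $\mathfrak m_xT^1_x$. ∎

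## 5. Unobstructedness

We deform $\varphi$ one order at a time and patch the local choices by Lemma 1.

Put $A_k=\mathbb C[t]/(t^{k+1})$. We use smooth functions and forms with coefficients in $A_k$, written as polynomials in $t$ of degree at most $k$. The operator $d$ treats $t$ as a constant. If $w$ is a tuple of such functions and $h$ is holomorphic with coefficients in $A_k$, then $h(w)$ is defined by Taylor expansion in $t$, and the chain rule holds. For an $n$-tuple we write $dw=dw_1\wedge\dots\wedge dw_n$.

**Definition.** A *volume form of order $k$* on an open set $W\subset V$ is a form
$$\Phi=\varphi+t\sigma_1+\dots+t^k\sigma_k$$
which locally equals $dw$ modulo $t^{k+1}$ for some $n$-tuple $w$.

The tuple $\zeta=w|_{t=0}$ satisfies $d\zeta=\varphi$ and hence $d\zeta_j\wedge\varphi=0$. So it is a system of local holomorphic coordinates.

Let $\mathcal O_\Phi$ be the sheaf of $A_k$-valued smooth functions $g$ with $dg\wedge\Phi=0$. It contains every $h(w)$. Conversely:

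> $(*)$ If $g=t^ig_i+t^{i+1}g_{i+1}+\cdots$ is a section of $\mathcal O_\Phi$, then $dg_i\wedge\varphi=0$, so $g_i$ is holomorphic.

Write $g_i=h_i(\zeta)$, subtract $t^ih_i(w)$, and repeat. This shows that locally every section of $\mathcal O_\Phi$ is $h(w)$ for a unique $h$. Thus $W_\Phi=(W,\mathcal O_\Phi)$ is a deformation of $W$ over $A_k$ with local coordinates $w$, and $\Phi$ is a relative holomorphic $n$-form on it.

Given $\Phi$ of order $k\ge0$, call an $n$-form $\sigma$ *admissible* if $\Phi+t^{k+1}\sigma$ is a volume form of order $k+1$. This is a local condition.

**Lemma 4.** *Admissible forms are closed and exist locally. If $\sigma$ is admissible, then $\sigma+\eta$ is admissible if and only if $\eta$ is closed and lies in $F^{n-1}$.*

*Proof.* Closedness is clear. Computing $dw$ modulo $t^{k+2}$ gives local existence.

Now work modulo $t^{k+2}$. Replacing $w$ by $w+t^{k+1}v$ changes $dw$ by $t^{k+1}$ times
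$$\sum_j d\zeta_1\wedge\dots\wedge dv_j\wedge\dots\wedge d\zeta_n=d(\iota_v\varphi)\in F^{n-1}, \tag{5}$$
where $v$ is regarded as the smooth vector field $\sum v_j\,\partial/\partial\zeta_j$.

Every closed $n$-form $\eta\in F^{n-1}$ is locally of the form (5). Indeed, by the Dolbeault lemma, $\eta^{n-1,1}=\bar\partial\xi$ for an $(n-1,0)$-form $\xi$. Then $\eta-d\xi$ is a holomorphic $n$-form, so it is $d$ of a holomorphic $(n-1)$-form. Finally, every $(n-1,0)$-form is $\iota_v\varphi$ for some $v$. This proves "if".

Conversely, suppose $dw$ and $dw'$ both reduce to $\Phi$. The $w'_j$ reduce to sections of $\mathcal O_\Phi$, so locally $w'=h(w)+t^{k+1}v$. By (5) and the chain rule,
$$dw'-a\,dw\in t^{k+1}F^{n-1},\qquad a=(\det Dh)(w).$$
Reducing modulo $t^{k+1}$ gives $a\equiv1$. So $(a-1)\,dw$ is $t^{k+1}$ times a multiple of $\varphi$, and $dw'-dw\in t^{k+1}F^{n-1}$. ∎

For $k=0$ the zero form is admissible. So $\varphi+t\sigma$ is a volume form of order 1 exactly when $\sigma\in F^{n-1}$ is closed. The Kodaira–Spencer class of the resulting deformation is $[\sigma]$. Indeed, if $w=\zeta+tv$, then $h\mapsto h+t\,v(h)$ is a local trivialization. The class is therefore represented by $\bar\partial v$, and $\bar\partial(\iota_v\varphi)=\sigma^{n-1,1}$ by (5).

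**Lemma 5.** *Let $\Phi$ be a volume form of order $k$ on $U=U_x$. Then $U_\Phi$ extends to a deformation of $X$ over $A_k$, and there is an admissible form on all of $U$.*

*Proof.* Since $H^1(U,\mathcal O)=0$, the functions $z_1,\dots,z_N$ lift to sections $Z_1,\dots,Z_N$ of $\mathcal O_\Phi$. Each $f_a(Z)$ is a section of $\mathcal O_\Phi$ with zero constant term. By $(*)$ and (1), its leading coefficient is the restriction of a holomorphic function on $B$. Subtracting leading terms as before, we find $\tilde f\in\mathcal O(B)[t]^c$ with
$$\tilde f|_{t=0}=f,\qquad \tilde f(Z)\equiv0\pmod{t^{k+1}}.$$

Since $f$ is a regular sequence, the equations $\tilde f=0$ define a flat deformation $X_m$ of $X$ over $A_m$ for every $m$. Put $U_m=X_m\setminus\{x\}$. Then $Z$ defines a morphism $U_\Phi\to U_k$ of deformations of $U$, which is necessarily an isomorphism. This proves the first assertion.

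Write $\Phi=Z^*\Psi$, where $\Psi$ is a relative holomorphic $n$-form on $U_k$. We lift both $\Psi$ and $Z$ to order $k+1$.

- Since $H^1(U,\Omega^n)\cong H^1(U,\mathcal O)=0$, the form $\Psi$ lifts to a relative holomorphic $n$-form $\Psi'$ on $U_{k+1}$.
- Write $\tilde f(Z)\equiv t^{k+1}r\pmod{t^{k+2}}$. Since $J$ has rank $c$ on $U$, there is a smooth $v\colon U\to\mathbb C^N$ with $Jv=-r$. Then $Z'=Z+t^{k+1}v$ satisfies $\tilde f(Z')\equiv0\pmod{t^{k+2}}$.

So $Z'^*\Psi'$ is defined on all of $U$ and reduces to $\Phi$. In local relative coordinates $u$ on $U_{k+1}$ we have
$$\Psi'=b\,du_1\wedge\dots\wedge du_n=d\Big(\int b\,du_1\Big)\wedge du_2\wedge\dots\wedge du_n .$$
Hence $Z'^*\Psi'$ is a volume form of order $k+1$, and its coefficient of $t^{k+1}$ is admissible. ∎

**Proof of (B).** Let $\Phi$ be a volume form of order $k$ on $V$. By Lemmas 4 and 5, there are admissible forms $\sigma_i$ on the sets $U_x$ and on small open sets covering $V$. By Lemma 4, they are closed and their differences lie in $F^{n-1}$. Lemma 1 gives a closed form $\sigma$ on $V$ with $\sigma-\sigma_i\in F^{n-1}$ for all $i$. By Lemma 4 again, $\sigma$ is admissible. So every volume form on $V$ extends to the next order.

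Now let $\theta\in\mathbb T^1_Y$ and $k\ge1$. By Lemma 2, $\theta$ is the class of a volume form of order 1 on $V$. Extend this to a volume form $\Phi$ of order $k$. By Lemma 5, $V_\Phi$ extends to a deformation of $Y$ over $A_k$. By (2), its first order part is $\theta$.

Let $(S,0)\subset(\mathbb T^1_Y,0)$ be the base of the Kuranishi family [Gra]. By versality, every $\theta\in\mathbb T^1_Y$ is the tangent vector of a map $\operatorname{Spec}A_k\to S$, for every $k\ge1$. Suppose the ideal of $S$ contained a nonzero power series, with lowest homogeneous part $P$ of degree $k$. Pulling it back to $A_k$ would give $P(\theta)t^k=0$ for every $\theta$. Then $P=0$, a contradiction. Hence $S$ is smooth. ∎

## 6. Smoothing

**Proof of (C).** Let $\mathcal Y\to S$ be the Kuranishi family. By (B), $S$ is smooth, so $\mathcal Y$ is smooth along $V$.

Near $x\in\Sigma$, the space $\mathcal Y$ is defined in $B\times S$ by $c$ equations $G(z,s)=0$ with $G(z,0)=f(z)$. The derivative
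$$\frac{\partial G}{\partial s}(x,0)\colon\ \mathbb T^1_Y\to\mathbb C^c=T^1_x/\mathfrak m_xT^1_x$$
is the $x$-component of the map in (A), so it is surjective. Hence $\mathcal Y$ is smooth at $x$ as well.

After shrinking $S$, the family is a proper holomorphic map of manifolds. By Sard's theorem and the proper mapping theorem, its critical values form a nowhere dense analytic subset of $S$. A small disc through $0$ which meets this subset at most in $0$ gives a smoothing of $Y$. ∎

**The refined statement in [FL].** Statement 1 appears as [FL, Theorem 3.10] with an additional conclusion, which also follows from Proposition 3.

There $K$ is the image of $T^1_x$ in $H^2_E(\widehat X,\Omega^{n-1})$. A certain subspace $K'\subset K$ is assumed to map isomorphically onto $H^2_E(\widehat X,\Omega^{n-1}(\log E))$, and $K$ is projected onto $K'$ along the kernel of its map to that group. The conclusion is that the composite $\mathbb T^1_Y\to T^1_x\to K\to K'$ is onto.

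By construction $T^1_x\to K'$ is onto. By the local cohomology sequence of $\Omega^{n-1}(\log E)$, its kernel is $L_x$. So the conclusion is exactly Proposition 3(a).

Similarly, Proposition 3(b) gives $0\ne T^1_x/L_x\subset H^2_E(\widehat X,\Omega^{n-1}(\log E))$. This is the nonvanishing in [FL, Theorem 2.1(vii)], which is deduced there from [FL2].
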